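\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Positivity of Ohtsuki Series of Surface Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

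\begin{abstract}
We determine the signs of all Ohtsuki invariants of the integral homology spheres that are links of normal surface singularities. For every such link other than $S^3$ and every simple Lie algebra, each coefficient of the Ohtsuki series in powers of $1-q$ is strictly positive. The coefficients grow factorially, at a rate which we read off from the splice diagram. The proof rests on a correlation inequality for Gaussian fields on a tree with values in a compact Lie algebra. The same method gives positivity for the Kashaev series of all algebraic knots, and hence for the generalized Fishburn numbers.

\smallskip
\noindent\emph{Key words:} Ohtsuki series; quantum invariant; surface singularity; splice diagram; correlation inequality.

\noindent\emph{2020 Mathematics Subject Classification:} 57K31; 57K16; 32S50; 60E15.
\end{abstract}

\maketitle

\section{Introduction}

A 3-manifold that comes from complex geometry carries a preferred orientation, and its invariants often have a preferred sign. The Casson invariant is a basic example: it is negative on every nontrivial homology sphere that is the link of a normal surface singularity. The Casson invariant is also the first term of an infinite sequence, the perturbative expansion of the quantum invariants. In this paper, we show that every term of this sequence has a definite sign.

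To be precise, let $Y$ be an oriented integral homology sphere and $\fg$ a simple complex Lie algebra. The quantum $\fg$-invariants of $Y$ at roots of unity of prime order determine a power series
\[
\tau^{\fg}_Y(q)=1+\sum_{n\geq1}\lambda^{\fg}_n(Y)(q-1)^n,
\]
the \emph{Ohtsuki series}. It was constructed by Ohtsuki \cite{Oh95} for $\slt$ and by Le \cite{Le03} in general. Its coefficients are integers \cite{Ha08,HL16}, and $\lambda_1^{\slt}=6\lambda$, where $\lambda$ is the Casson invariant \cite{Mu94}. The geometric content of the higher coefficients is poorly understood. Already for $\lambda_2$, Lin and Wang \cite[Section~1]{LW95} remarked that they did not know what kind of obstruction it represents.

For the Poincar\'e sphere, oriented as the link of $x^2+y^3+z^5=0$, one has \cite{LZ99}
\[
\tau^{\slt}_Y(q)=1+6(1-q)+45(1-q)^2+464(1-q)^3+6224(1-q)^4+\cdots.
\]
The problem we solve is whether this positivity holds in all degrees, for all singularities with homology sphere link, and for all $\fg$. We do not know of a place where it has been stated as a conjecture in this generality.

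Earlier work gives formulas and asymptotics. For Seifert homology spheres there are closed formulas by Lawrence and Rozansky \cite{LR99} and Hikami \cite{Hi05,Hi06} for $\slt$, and by Mari\~no \cite{Ma05} in higher rank. They contain terms of both signs. For series attached to a partial theta function in one variable, Goswami, Jha, Kim and Osburn \cite{GJKO23} found the asymptotics and the eventual signs of the coefficients, extending work of Zagier \cite{Za01}. This one-variable description is special to $\slt$ and to Seifert fibrations. For arbitrary $Y$ and $\fg$, Garoufalidis and Le \cite{GL08} proved an upper bound $|\lambda_n^{\fg}(Y)|\leq C^n n!$.

\subsection{Main results}

By a \emph{singularity link} we mean an integral homology sphere $Y\neq S^3$ which is the link of a normal complex surface singularity, with its natural orientation. Equivalently, $Y$ is the boundary of a negative definite unimodular plumbing of spheres along a tree. We use the conventions of \cite{Le03} for $q$.

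\begin{Theorem}\label{thm:main}
Let $Y$ be a singularity link and $\fg$ a simple Lie algebra. Then all coefficients of the power series $\tau_Y^{\fg}(e^{-t})$ in $t$ are strictly positive.
\end{Theorem}

The series $t=-\log q$ has positive coefficients in $1-q$, so the theorem determines the signs of the Ohtsuki invariants.

\begin{Corollary}\label{cor:signs}
For every singularity link $Y$, every $\fg$ and every $n\geq1$, we have $(-1)^n\lambda_n^{\fg}(Y)>0$.
\end{Corollary}

Thus each $\lambda_n^{\fg}$ gives an obstruction to being a singularity link. The size of these integers is governed by the splice diagram of $Y$ (see Section~\ref{ss:splice}). Let $d(Y)$ be the maximum, over the nodes of the diagram, of the product of the weights at the node. Let $\theta$ be the highest root of $\fg$, with short roots of squared length $2$.

\begin{Theorem}\label{thm:growth}
For every singularity link $Y$ and every $\fg$,
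\[
\lim_{n\to\infty}\left(\frac{|\lambda_n^{\fg}(Y)|}{n!}\right)^{1/n}=\frac{|\theta|^2\,d(Y)}{2\pi^2}.
\]
In particular, $\tau_Y^{\fg}$ diverges, and it determines $d(Y)$.
\end{Theorem}

For example, the limit is $30/\pi^2$ for the Poincar\'e sphere and any simply laced $\fg$. For $\slt$ we also prove that $\log\tau_Y^{\slt}(e^{-t})$ has positive coefficients (Proposition~\ref{prop:log}).

\subsection{Knots and correlations}

The counterpart of the Ohtsuki series for a knot $K\subset S^3$ is the Taylor series of the Kashaev invariant. It has a version $\langle K\rangle^{\fg}(q)$ for every $\fg$, which we recall in Section~\ref{sec:knots}. An \emph{algebraic knot} is the link of an irreducible singular plane curve germ.

\begin{Theorem}\label{thm:knots}
For every algebraic knot $K$ and every $\fg$,
\[
\langle K\rangle^{\fg}(e^{-t})=1+\sum_{n\geq2}c_nt^n\qquad\text{with all } c_n>0.
\]
\end{Theorem}

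For the torus knots $T(3,2^m)$, this implies that all generalized Fishburn numbers of \cite{BB21} are positive. Their asymptotics and signs were studied in \cite{GJKO23}.

The proofs begin by writing each series as the expectation of a function of Gaussian vectors in the compact form of $\fg$, one vector for each node of the splice diagram. The logarithm of the integrand has nonnegative coefficients, with two exceptions. One is a linear term involving Dedekind sums, which can be large and negative. The other, present only for closed manifolds, is the normalization by the invariant of $S^3$, whose coefficients alternate. We control the first by a correlation inequality (Theorem~\ref{thm:corr}), and the second by locating the roots of a sequence of polynomials (Lemma~\ref{lem:roots}).

\section{Plumbed manifolds}\label{sec:plumbed}

In this section, we express the Ohtsuki series of a negative definite plumbed homology sphere as a Gaussian expectation. Formulas of this type are known from \cite{BL04,LR99,Ma05,Ro98}. We derive the version we need from the definition, because the exact normalization matters for the signs.

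Let $\Gamma$ be a tree with $s$ vertices, framings $m_v$ and degrees $\delta_v$. Its plumbing matrix $M$ has diagonal entries $m_v$ and an entry $1$ for each pair of adjacent vertices. We assume that $M$ is negative definite and $\det(-M)=1$, and we put $C=-M^{-1}$. The plumbed manifold $Y$ is obtained by surgery on a link $L$ of unknots, two of which form a Hopf link when the corresponding vertices are adjacent.

Choose a root $o$ of $\Gamma$, and let $p(v)$ be the parent of a vertex $v\neq o$. Starting from the vertices without children, define numbers $k_v$ by
\begin{equation}\label{eq:pivots}
\frac1{k_v}=-m_v-\sum_{p(w)=v}k_w .
\end{equation}
The numbers $1/k_v$ are the pivots of Gaussian elimination for $-M$. Hence $k_v>0$ and $\prod_vk_v=1$.

\subsection{Lie algebras and Gaussian fields}

Let $\fk$ be the compact form of $\fg$, with Cartan subalgebra $\ft$ and Weyl group $W$. Using an invariant inner product, we view roots as vectors $\alpha\in\ft$, so that $\ad x$ has eigenvalues $i(\alpha,x)$ on the root spaces. We scale the inner product so that short roots have $|\alpha|^2=2$. Let $\rho$ be half the sum of the positive roots, $n_+$ their number, and $h^\vee$ the dual Coxeter number. Put $N=\dim\fg$ and $h=|\theta|^2h^\vee/2$. We use the standard identities
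\begin{equation}\label{eq:lie}
\sum_{\alpha>0}(\alpha,x)^2=h|x|^2,\qquad |\rho|^2=\frac{hN}{12},\qquad 0<(\alpha,\rho)<h\quad(\alpha>0).
\end{equation}

We identify invariant functions on $\fk$ with $W$-invariant functions on $\ft$. Put $\varpi(x)=\prod_{\alpha>0}(\alpha,x)$. Harish-Chandra's formula \cite{HC57} for the Laplacian of an invariant function is
\begin{equation}\label{eq:radial}
\varpi\cdot\Delta_{\fk}f=\Delta_{\ft}(\varpi f).
\end{equation}
Define invariant functions
\[
j(x)=\prod_{\alpha>0}\frac{\sin((\alpha,x)/2)}{(\alpha,x)/2},\qquad
P_m(x)=\sum_{\alpha>0}(\alpha,x)^{2m}=\tfrac12\Tr\bigl((-\ad^2x)^m\bigr),
\]
and write $j_t(X)=j(\sqrt t\,X)$. The product formula for the sine gives the first identity below. The Weyl denominator formula and \eqref{eq:radial} give the second:
\begin{equation}\label{eq:j}
-\log j_t=\sum_{m\geq1}\frac{\zeta(2m)}{m(2\pi)^{2m}}\,P_m\,t^m,\qquad \Delta_{\fk}\,j=-|\rho|^2j .
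\end{equation}
We also put
\[
\psi(t)=\prod_{\alpha>0}\frac{t(\alpha,\rho)/2}{\sinh(t(\alpha,\rho)/2)} .
\]

Let $Z_v$ be independent standard Gaussian vectors in $\fk$. The \emph{Gaussian field of $\Gamma$} is defined by
\begin{equation}\label{eq:field}
X_o=\sqrt{k_o}\,Z_o,\qquad X_v=k_vX_{p(v)}+\sqrt{k_v}\,Z_v\quad(v\neq o).
\end{equation}
By \eqref{eq:pivots}, its density is proportional to $\exp\bigl(\frac12\sum_{v,w}M_{vw}(X_v,X_w)\bigr)$. So its law does not depend on the root, and its covariance is $C\otimes\mathrm{Id}_{\fk}$. Expectations of formal power series are always taken coefficient by coefficient.

\subsection{The Ohtsuki series}

We recall the definition from \cite{Le03}. Let $\Lambda\subset\Lambda'$ be the root and weight lattices, and choose an integer $D\geq 1$ with $(\Lambda',\Lambda')\subset\frac1D\ZZ$. The color $\mu$ stands for the module of highest weight $\mu-\rho$. Put
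\[
S(\mu,\nu)=\sum_{w\in W}\sgn(w)q^{(\mu,w\nu)},\qquad a(\mu)=S(\mu,\rho).
\]
The quantum invariant of $L$, multiplied by the quantum dimensions of the colors, is
\begin{equation}\label{eq:QL}
Q_L\bigl((\mu_v)_v\bigr)=\prod_v q^{m_v(|\mu_v|^2-|\rho|^2)/2}\,\frac{a(\mu_v)}{a(\rho)}\,\frac{S(\mu_v,\mu_{p(v)})}{a(\mu_{p(v)})},\qquad\mu_{p(o)}:=\rho .
\end{equation}

Let $r$ be a large prime and $\xi$ a primitive $r$-th root of unity. For colors in $\rho+\Lambda$, the expression \eqref{eq:QL} is a Laurent polynomial in $q$. We may therefore evaluate it at $\xi$ by reducing all rational exponents modulo $r$. Call $\mu\in(\rho+\Lambda)/r\Lambda\cong\Lambda'/r\Lambda'$ \emph{regular} if $a(\mu)\neq0$ at $q=\xi$. The projective quantum invariant of $Y$ is
\[
\tau^{P\fg}_Y(\xi)=\frac{F_L}{(F_{U_-})^s},\qquad F_L=|W|^{-s}\sum_{\mu_v\text{ regular}}Q_L\big|_{q=\xi},
\]
where $U_-$ is the unknot with framing $-1$. By \cite[Theorem~5.1]{Le03}, there is a unique series $\tau_Y^{\fg}=\sum_n\lambda_n^{\fg}(Y)(q-1)^n$ with rational coefficients such that, for each $n$ and all large primes $r$,
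\begin{equation}\label{eq:fermat}
\tau_Y^{P\fg}(\xi)\equiv\sum_{i\leq n}\lambda_i^{\fg}(Y)(\xi-1)^i\pmod{(\xi-1)^{n+1}}\quad\text{in }\ZZ_{(r)}[\xi].
\end{equation}
Its constant term is $1$.

\begin{Proposition}\label{prop:gauss}
With the notation above,
\[
\tau^{\fg}_Y(e^{-t})=\psi(t)\,e^{(3s+\Tr M)|\rho|^2t/2}\;\EE\prod_vj_t(X_v)^{2-\delta_v}.
\]
\end{Proposition}

\begin{proof}
We first evaluate the finite sum, then expand it at $q=1$, and finally recognize the result as an expectation.

\emph{Step 1.} Consider the group ring of $\Lambda'$ over $\ZZ[q^{\pm1/2D}]$, with basis $e^\beta$. For an element $g$, let $g(\mu)$ be the result of substituting $e^\beta\mapsto q^{(\beta,\mu)}$. The element $a=\sum_w\sgn(w)e^{w\rho}$ divides every anti-invariant element. For an integer $n$, let $\LC_n$ be the linear map $e^\beta\mapsto q^{n|\beta|^2/2}e^{n\beta}$, which commutes with $W$. Given integers $\mathbf n=(n_v)$, define invariant elements $g_v$ recursively, and then $\Theta$, by
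\begin{equation}\label{eq:rec}
g_v=a^{-1}\LC_{n_v}\Bigl(a\prod_{p(w)=v}g_w\Bigr),\qquad
\Theta(\mathbf n;\mu)=q^{(n_o|\mu|^2-(3s+\Tr M)|\rho|^2)/2}\,g_o(\mu).
\end{equation}

Choose $n_v\equiv k_v\pmod r$ and set $q=\xi$. Let $\gamma(m)=\sum_{\nu\in\Lambda'/r\Lambda'}\xi^{m|\nu|^2/2}$. Take the factors of \eqref{eq:QL} indexed by $v$ and its descendants, and sum over the colors of these vertices, with a factor $1/|W|$ for each. We claim that for regular $\mu_{p(v)}=\mu$ the result is
\begin{equation}\label{eq:partial}
\xi^{k_v|\mu|^2/2}g_v(\mu)\prod_{w}\frac{\xi^{-m_w|\rho|^2/2}\gamma(-1/k_w)}{a(\rho)},
\end{equation}
where $w$ runs over $v$ and its descendants. Assume this for the children of $v$, and write $a\prod_{p(w)=v}g_w=\sum_\beta c_\beta e^\beta$. By \eqref{eq:pivots}, the sum over $\nu=\mu_v$ is, apart from the constant factors,
\[
\frac1{|W|\,a(\mu)}\sum_{\nu\text{ regular}}\xi^{-|\nu|^2/2k_v}S(\nu,\mu)\sum_\beta c_\beta\xi^{(\beta,\nu)}.
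\]
The inner sum vanishes for nonregular $\nu$, so we may sum over all $\nu$. It is anti-invariant, so we may replace $S(\nu,\mu)/|W|$ by $\xi^{(\nu,\mu)}$. Completing the square gives
\[
\frac{\gamma(-1/k_v)}{a(\mu)}\sum_\beta c_\beta\xi^{k_v|\beta+\mu|^2/2}=\gamma(-1/k_v)\,\xi^{k_v|\mu|^2/2}g_v(\mu),
\]
which proves \eqref{eq:partial}.

In particular, $F_{U_-}=\xi^{3|\rho|^2/2}\gamma(-1)/a(\rho)$. The quotient $\gamma(m)/\gamma(1)$ is the Legendre symbol of $m$ raised to the rank of $\fg$. Since $\prod_vk_v=1$, we get $\prod_v\gamma(-1/k_v)=\gamma(-1)^s$. Therefore
\[
\tau_Y^{P\fg}(\xi)=\Theta(\mathbf n;\rho)\big|_{q=\xi}.
\]

\emph{Step 2.} Substitute $q=e^{-t}$ and $e^\beta=e^{(\beta,y)}$, and expand in $t$ and $y\in\ft$. Then $\LC_n$ becomes the operator $f\mapsto(e^{-tn\Delta_{\ft}/2}f)(ny)$, and $a$ becomes $\varpi(y)$ times a unit. Evaluation at $\mu$ is the substitution $y=-t\mu$. Hence the coefficient of each power of $q-1$ in $\Theta(\mathbf n;\mu)$ is a polynomial in $\mathbf n$ and $\mu$ with rational coefficients. This defines $\Theta(\mathbf k;\mu)$ for the rational vector $\mathbf k=(k_v)$.

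For $r$ large and $c\in\frac1{2D}\ZZ$, we have $\xi^c\equiv\sum_{i\leq n}\binom ci(\xi-1)^i$ modulo $(\xi-1)^{n+1}$, because $(\xi-1)^{r-1}$ divides $r$. Moreover, the values of the first $n+1$ of our polynomials at $\mathbf n$ and at $\mathbf k$ agree modulo $r$. Comparing with \eqref{eq:fermat}, we obtain $\tau_Y^{\fg}=\Theta(\mathbf k;\rho)$.

\emph{Step 3.} Take $\mathbf n=\mathbf k$ and put $y=i\sqrt t\,x$. Then $a=(i\sqrt t)^{n_+}\varpi(x)j_t(x)$, and $\LC_k$ becomes $f\mapsto(e^{k\Delta_{\ft}/2}f)(kx)$. By \eqref{eq:radial}, the recursion \eqref{eq:rec} reads
\begin{equation}\label{eq:rec2}
(j_tg_v)(X)=k_v^{n_+}\,\EE\Bigl[\Bigl(j_t\prod_{p(w)=v}g_w\Bigr)\bigl(k_vX+\sqrt{k_v}\,Z_v\bigr)\Bigr].
\end{equation}
A vertex $v\neq o$ has $\delta_v-1$ children, so the function under the expectation is $j_t^{2-\delta_v}\prod_w(j_tg_w)$.

At the root, let $g=\prod_{p(w)=o}g_w$, and let $Z'$ be a standard Gaussian vector in $\ft$. Then
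\[
a(\rho)\,q^{k_o|\rho|^2/2}g_o(\rho)=\EE\bigl[(e^\rho ag)(\sqrt{k_o}\,Z')\bigr]=\frac1{|W|}\EE\bigl[(a^2g)(\sqrt{k_o}\,Z')\bigr].
\]
For positive integer parameters, both sides of the first equality are $\sum_\beta c_\beta q^{k_o|\beta+\rho|^2/2}$, and it extends to $\mathbf k$ by polynomiality. The second equality follows by averaging over $W$. By the Weyl integration formula, the last expression is a constant multiple of $t^{n_+}\EE[(j_t^2g)(X_o)]$. Also, $t^{n_+}/a(\rho)$ is a constant multiple of $\psi(t)$. Inserting \eqref{eq:rec2} for all $v\neq o$ and using \eqref{eq:field}, we get the proposition up to a constant factor. Both sides have constant term $1$, so this factor is $1$.
\end{proof}

\section{Ohtsuki series and splice diagrams}

From now on, $Y$ is a singularity link and $\Gamma$ is its minimal plumbing graph, so that $m_v\leq-2$ whenever $\delta_v\leq2$. Vertices of degree $1$ are \emph{leaves}, and vertices of degree at least $3$ are \emph{nodes}. There is at least one node, because $Y\neq S^3$.

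\subsection{Splice diagrams}\label{ss:splice}

The \emph{weights} at a node $v$ are the numbers $\det(-M')$, where $M'$ runs over the plumbing matrices of the components of $\Gamma\setminus v$. Their product is $d_v=C_{vv}$, and $d(Y)=\max_vd_v$. The \emph{splice diagram} is the tree $\Gamma$ with its vertices of degree $2$ suppressed, decorated by these weights. A component of $\Gamma\setminus v$ containing no node is a \emph{leg}. By minimality, the weight of a leg is at least $2$.

We use three facts from \cite{EN85}. The weights at each node are pairwise coprime. If an edge of the splice diagram joins nodes $v$ and $w$, and carries the weights $e_v$ and $e_w$ at its ends, then
\begin{equation}\label{eq:edge}
e_ve_w>(d_v/e_v)(d_w/e_w).
\end{equation}
Finally, $Y$ is obtained by splicing the Seifert homology spheres whose multiplicities are the weights at the individual nodes, each oriented as the link of a singularity.

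The following consequences are standard, and we include the short proof.

\begin{Lemma}\label{lem:casson}
We have $d(Y)\geq30$ and $\lambda(Y)\leq-1$.
\end{Lemma}

\begin{proof}
Let $v$ be a node with $d_v=d(Y)$. If $e_v=1$ in \eqref{eq:edge}, then $d_w\geq e_w>d_v$, which is impossible. So all weights at $v$ are at least $2$, and $d_v\geq2\cdot3\cdot5$.

The Casson invariant is additive under splicing \cite{BN90,FM88}. A node with at most two weights greater than $1$ contributes $\lambda(S^3)=0$. Suppose that the weights greater than $1$ at a node are $a_1,\dots,a_l$, with $l\geq3$ and product $A$. Then \cite{NW90}
\[
-24\lambda(\Sigma(a_1,\dots,a_l))=3-\frac1A+A\Bigl(l-2-\sum_i\frac1{a_i^2}\Bigr)+12\sum_i\mathbf s(A/a_i,a_i),
\]
where $\mathbf s$ is the Dedekind sum. We have $12|\mathbf s(A/a_i,a_i)|<a_i\leq A/6$, and $\sum_ia_i^{-2}<1/2$ by coprimality. So the right-hand side exceeds $A(l-5/2-l/6)\geq0$. The node $v$ is of this kind, and $\lambda(Y)$ is an integer.
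\end{proof}

\subsection{Reduction to the nodes}

For a node $v$ and $m\geq1$, put
\[
\kappa_{v,m}=\delta_v-2-\sum_a a^{-2m},
\]
where $a$ runs over the weights of the legs at $v$. Then $\kappa_{v,m}\geq\delta_v-2-\delta_v/4\geq1/4$. Define nonnegative random variables
\begin{equation}\label{eq:U}
U_m=\frac{\zeta(2m)}{m(2\pi)^{2m}}\sum_{v\text{ node}}\kappa_{v,m}P_m(X_v).
\end{equation}
By \eqref{eq:lie}, we have $U_1=\frac h{24}\sum_v\kappa_{v,1}|X_v|^2$.

Gukov, Katzarkov and Svoboda \cite[Theorem~3.5]{GKS25} showed that the sum of the $\widehat Z$-series depends only on the splice diagram, up to a power of $q$ which comes from the leaves and is fixed by the Casson--Walker invariant. The next proposition applies their argument to the expectation in Proposition~\ref{prop:gauss}.

\begin{Proposition}\label{prop:nodes}
Let $V=U_1-\EE U_1+hN|\lambda(Y)|$. Then
\[
\tau_Y^{\fg}(e^{-t})=\psi(t)\,\EE\exp\Bigl(tV+\sum_{m\geq2}t^mU_m\Bigr).
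\]
\end{Proposition}

\begin{proof}
Choose a node as the root. Vertices of degree $2$ do not occur in the integrand of Proposition~\ref{prop:gauss}. Let $w$ be the leaf on a leg of weight $a$ at a node $v$. The product of the numbers $k_u$ along this leg is $1/a$. By \eqref{eq:field}, $X_w=X_v/a+\sigma_wZ'_w$, where $\sigma_w>0$. The vectors $Z'_w$ are standard Gaussian, independent of each other and of the vectors at the nodes. By \eqref{eq:j}, averaging over $Z'_w$ turns $j_t(X_w)$ into $e^{-\sigma_w^2|\rho|^2t/2}j_t(X_v/a)$. Using \eqref{eq:j} again, we obtain
\[
\tau_Y^{\fg}(e^{-t})=\psi(t)\,e^{ct}\,\EE\exp\sum_{m\geq1}t^mU_m
\]
for a constant $c$. The coefficient of $t$ is $c+\EE U_1$. By Proposition~\ref{prop:gauss}, it is also
\[
\frac{|\rho|^2}2\Bigl(3s+\Tr M+\sum_v(2-\delta_v)(M^{-1})_{vv}\Bigr).
\]
The bracket equals $-24\lambda(Y)$ by \cite[p.~296]{NN02}. So $c+\EE U_1=hN|\lambda(Y)|$ by \eqref{eq:lie} and Lemma~\ref{lem:casson}.
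\end{proof}

\begin{Example}
For $\fg=\slt$, let $B$ be the matrix $(\kappa_{v,1}C_{vw})$ indexed by the nodes. The proposition gives
\[
\log\tau^{\slt}_Y(e^{-t})=6|\lambda(Y)|\,t+\frac1{48}\Bigl(\Tr B^2+\sum_{v\text{ node}}\kappa_{v,2}d_v^2-2\Bigr)t^2+\cdots.
\]
For the Poincar\'e sphere this is $6t+24t^2+\cdots$, so $\lambda_2=45$, as in the introduction.\footnote{For $\Sigma(2,5,7)$ we get $\lambda_2=222$, and $210$ for the opposite orientation. These values also follow from the formula of \cite{LR99}. The value $-66$ printed in the preprint \cite[Example~5.2]{LW95} disagrees with that formula.} Next take two nodes with legs of weights $2,3$ and $2,5$, joined by an edge with weights $7$ and $11$. The restriction of $C$ to the nodes is $\left(\begin{smallmatrix}42&60\\60&110\end{smallmatrix}\right)$, and $\lambda(Y)=-4$. The logarithm is $24t+480t^2+\cdots$, so
\[
\tau_Y^{\slt}(q)=1+24(1-q)+780(1-q)^2+\cdots.
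\]
\end{Example}

The variable $V$ can take negative values. For $\Sigma(2,3,7)$ and $\slt$, its minimum is $-83/168$. So the integrand in Proposition~\ref{prop:nodes} does not have nonnegative coefficients, even before we multiply by $\psi$.

\section{A correlation inequality}

We now show that weighting the Gaussian measure by a product of the $U_m$ can only move $V$ upwards. The relevant order is the majorization order of the Weyl group, studied by Eaton and Perlman \cite{EP77}. To pass from monotonicity to correlation, we use the semigroup argument of Herbst and Pitt \cite{HP91}.

\begin{Definition}
For $x,y$ in the closed dominant chamber of $\ft$, write $x\preceq y$ if $y-x$ is a nonnegative combination of simple roots. A continuous invariant function $f$ on $\fk$ of polynomial growth is \emph{increasing} if $x\preceq y$ implies $f(x)\leq f(y)$. A continuous function on $\fk^s$ of polynomial growth is \emph{increasing} if it is invariant and increasing in each variable separately.
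\end{Definition}

For $\fk=\mathfrak{su}(n)$, these are Schur-convex functions of the eigenvalues. The chamber is convex, so a smooth invariant function $f$ of polynomial growth is increasing exactly when $(\nabla f(x),\alpha_i)\geq0$ for all dominant $x$ and all simple roots $\alpha_i$. This holds if $f$ is convex, because the restriction of $f$ to a line parallel to $\alpha_i$ is symmetric about the wall $\alpha_i^\perp$. In particular, $P_m$ is increasing: it is a multiple of a power of a Schatten norm of $\ad X$. Sums and products of nonnegative increasing functions are increasing.

Let $H_uf(X)=\EE f(X+\sqrt u\,Z)$ be the heat semigroup of $\fk$.

\begin{Lemma}\label{lem:heat}
If $f$ and $g$ are increasing functions on $\fk$ and $u>0$, then $H_uf$ is increasing, and $H_u(fg)\geq H_uf\cdot H_ug$.
\end{Lemma}

\begin{proof}
Start a Brownian motion in $\fk$ at a point of the open dominant chamber. It never meets the set of singular elements, which has codimension $3$. By \eqref{eq:radial}, its dominant representative solves
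\[
dx_u=dB_u+\sum_{\alpha>0}\frac{\alpha}{(\alpha,x_u)}\,du,
\]
where $B$ is a Brownian motion in $\ft$ (see also \cite{Gr99}). The drift is locally Lipschitz in the open chamber. Hence this equation has a unique strong solution, which stays in the open chamber for all time.

Take two solutions $x_u$ and $y_u$ driven by the same $B$, with $x_0\preceq y_0$. Write $y_u-x_u=\sum_iz_i(u)\alpha_i$, and write $\alpha=\sum_ln_l(\alpha)\alpha_l$ for each positive root. Subtracting the two equations gives a linear system with continuous coefficients,
\[
z_l'=\sum_iA_{li}(u)z_i,\qquad A_{li}(u)=-\sum_{\alpha>0}\frac{n_l(\alpha)\,(\alpha,\alpha_i)}{(\alpha,x_u)(\alpha,y_u)}.
\]
Let $l\neq i$. The root $\alpha_i$ does not contribute to $A_{li}$. The reflection $\alpha\mapsto\alpha'$ in $\alpha_i^\perp$ permutes the other positive roots, preserves $n_l$, and changes the sign of $(\alpha,\alpha_i)$. A pair $\alpha,\alpha'$ with $(\alpha,\alpha_i)>0$ contributes
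\[
n_l(\alpha)(\alpha,\alpha_i)\left(\frac1{(\alpha',x_u)(\alpha',y_u)}-\frac1{(\alpha,x_u)(\alpha,y_u)}\right)\geq0,
\]
since $\alpha-\alpha'$ is a positive multiple of $\alpha_i$. So $A_{li}\geq0$ for $l\neq i$. A linear system with this property preserves the nonnegative orthant. Thus $x_u\preceq y_u$ for all $u$, and
\[
H_uf(x_0)=\EE f(x_u)\leq\EE f(y_u)=H_uf(y_0).
\]
For points of the closed chamber, add $\varepsilon\rho$ to both and let $\varepsilon\to0$. This proves the first claim.

The gradient of a smooth increasing function at a dominant point is a dominant vector of $\ft$, and two dominant vectors have nonnegative inner product. By invariance, the gradients of two smooth increasing functions have nonnegative inner product everywhere on $\fk$. Therefore, for $0<u'<u$,
\[
\frac d{du'}H_{u'}\bigl(H_{u-u'}f\cdot H_{u-u'}g\bigr)=H_{u'}\bigl((\nabla H_{u-u'}f,\nabla H_{u-u'}g)\bigr)\geq0 .
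\]
The function being differentiated is continuous on $[0,u]$. Comparing its values at the endpoints gives the second claim.
\end{proof}

\begin{Theorem}\label{thm:corr}
Let $X=(X_v)$ be the Gaussian field of $\Gamma$. If $F$ and $G$ are increasing functions on $\fk^s$, then
\[
\EE[F(X)G(X)]\geq\EE F(X)\cdot\EE G(X).
\]
\end{Theorem}

\begin{proof}
We prove this for every field of the form \eqref{eq:field} with positive $k_v$, by induction on the number of vertices. For one vertex it is Lemma~\ref{lem:heat}. Otherwise, let $w\neq o$ be a vertex without children. Let $F'$ and $G'$ be the conditional expectations of $F$ and $G$ given all $X_v$ with $v\neq w$. They are obtained by applying $H_{k_w}$ in the variable $X_w$ and then substituting $k_wX_{p(w)}$ for it. By Lemma~\ref{lem:heat}, they are increasing, and the conditional expectation of $FG$ is at least $F'G'$. Now apply the induction hypothesis to $F'$ and $G'$.
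\end{proof}

\section{Signs and growth}

Define random variables $G_n$ by
\begin{equation}\label{eq:G}
\exp\sum_{m\geq2}t^mU_m=\sum_{n\geq0}G_nt^n .
\end{equation}
They are nonnegative increasing functions of the field, with $G_0=1$ and $G_n\geq U_n$ for $n\geq2$. The variable $V$ is increasing too. It remains to deal with the factor $\psi$.

\subsection{The normalizing factor}

Let $b$ run over the numbers $(\alpha,\rho)/2\pi n$, where $\alpha>0$ and $n\geq1$. By \eqref{eq:lie},
\begin{equation}\label{eq:b}
0<b<\frac h{2\pi},\qquad\sum_bb^2=\frac{h|\rho|^2}{24}=\frac{h^2N}{288}.
\end{equation}
We have $\psi(t)=\prod_b(1+b^2t^2)^{-1}$. Hence
\begin{equation}\label{eq:psi}
\psi(t)=\chi(t)\prod_b(1-b^4t^4)^{-1},\qquad\text{where }\chi(t)=\prod_b(1-b^2t^2).
\end{equation}
The second factor of $\psi$ has nonnegative coefficients, so we only need to control $\chi$. Define polynomials $p_l(y)=\chi(d/dy)\,y^l$, so that
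\[
\chi(t)e^{ty}=\sum_{l\geq0}p_l(y)\frac{t^l}{l!}.
\]
The polynomial $p_l$ is monic of degree $l$, and $p_l(-y)=(-1)^lp_l(y)$. Put
\[
R_l=h\Bigl(\frac l4+\frac N{20}\Bigr).
\]

\begin{Lemma}\label{lem:roots}
For $l\geq1$, all roots of $p_l$ are real and lie in $[-R_l,R_l]$. Moreover, $|p_l|\leq R_l^l$ on this interval.
\end{Lemma}

\begin{proof}
We use the barrier method of Batson, Spielman and Srivastava \cite{BSS12}. Put $\varphi=4/h$, so that $b\varphi<2/\pi$. For a monic polynomial $p$ with real roots, call $y_0$ a \emph{barrier} if it exceeds all roots and $\Phi=p'/p$ satisfies $\Phi(y_0)\leq\varphi$. For $p=y^l$, the number $hl/4$ is a barrier.

The operators $1\pm b\,d/dy$ preserve the property of having only real roots. So $\tilde p=p-b^2p''$ has real roots. We claim that if $y_0$ is a barrier for $p$, then $y_0+\eta$ is a barrier for $\tilde p$, where
\[
\eta=\frac{2b^2\varphi}{1-b^2\varphi^2}.
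\]
On $[y_0,\infty)$, the function $\Phi$ is positive, decreasing and convex, and $p''/p=\Phi^2+\Phi'\leq\varphi^2$. Hence $\tilde p>0$ there, and
\[
\frac{\tilde p'}{\tilde p}=\Phi+\frac{b^2(-2\Phi\Phi'-\Phi'')}{1-b^2(\Phi^2+\Phi')}\leq\Phi+\eta|\Phi'|.
\]
By convexity, the value of the right-hand side at $y_0+\eta$ is at most $\Phi(y_0)$. This proves the claim.

By \eqref{eq:b}, the sum of the shifts $\eta$ over all $b$ is at most
\[
\frac{8}{h}\cdot\frac{h^2N}{288}\cdot\frac1{1-4/\pi^2}<\frac{hN}{20}.
\]
So each finite subproduct of $\chi(d/dy)$ sends $y^l$ to a polynomial whose roots are real and at most $R_l$. The same holds for the limit $p_l$, by continuity of the roots. By parity, $p_l$ is a product of factors $y^2-r_i^2$ with $0\leq r_i\leq R_l$, and of one factor $y$ if $l$ is odd. Both assertions follow.
\end{proof}

The next lemma says that the moments of $V$ are large compared with these roots.

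\begin{Lemma}\label{lem:moments}
For $l\geq1$, both $\EE V^l$ and $\EE\,p_l(V)$ are greater than $(2R_{l+1})^l$.
\end{Lemma}

\begin{proof}
Let $\beta_i>0$ be the eigenvalues of the matrix $\frac h{12}\bigl(\sqrt{\kappa_{v,1}}\,C_{vw}\sqrt{\kappa_{w,1}}\bigr)$, indexed by the nodes. Since $U_1$ is a quadratic form in a Gaussian vector, $\EE e^{tU_1}=\prod_i(1-\beta_it)^{-N/2}$. Thus
\begin{equation}\label{eq:cumulants}
\log\EE e^{tV}=hN|\lambda(Y)|\,t+\frac N2\sum_{m\geq2}\sum_i\beta_i^m\frac{t^m}m .
\end{equation}
If $\delta_v=3$, coprimality of the weights gives $\kappa_{v,1}\geq1-\frac14-\frac19-\frac1{25}=\frac{539}{900}$. If $\delta_v\geq4$, then $\kappa_{v,1}\geq1$. The largest eigenvalue of a symmetric matrix is at least each diagonal entry. So Lemma~\ref{lem:casson} gives
\[
\max_i\beta_i\geq\frac h{12}\cdot\frac{539}{900}\cdot30>1.49\,h .
\]
By \eqref{eq:b}, the coefficient of $t^m$ in $\log\chi(t)$ vanishes for odd $m$, and for even $m$ its absolute value is
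\[
\frac2m\sum_bb^m\leq\frac N{2m}\cdot\frac{h^m}{72}.
\]
We have $1.49^m-\frac1{72}>1.4^m$ for $m\geq2$, and $|\lambda(Y)|\geq1$. Therefore both $\log\EE e^{tV}$ and $\log(\chi(t)\EE e^{tV})$ dominate $-\frac N2\log(1-1.4ht)$ coefficient by coefficient. Exponentiating, we find that $\EE V^l$ and $\EE\,p_l(V)$ are at least
\[
(1.4h)^l\prod_{i=1}^l\Bigl(\frac N2-1+i\Bigr).
\]
The geometric mean is superadditive, $N\geq3$, and $(l!)^{1/l}\geq(l+1)/e$. So the $l$-th root of this number is at least
\[
1.4h\Bigl(\frac N6+\frac{l+1}e\Bigr)>h\Bigl(\frac N{10}+\frac{l+1}2\Bigr)=2R_{l+1}.\qedhere
\]
\end{proof}

\subsection{Positivity}

\begin{Proposition}\label{prop:key}
For each $l\geq0$ there is $\varepsilon_l>0$ such that $\EE[p_l(V)G]\geq\varepsilon_l\,\EE G$ for every nonnegative increasing function $G$ of the field.
\end{Proposition}

\begin{proof}
It suffices to find a continuous nondecreasing function $f\leq p_l$ on $\mathbb R$, of polynomial growth, with $\EE f(V)>0$. Indeed, $f(V)$ is then an increasing function of the field, and Theorem~\ref{thm:corr} gives
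\[
\EE[p_l(V)G]\geq\EE[f(V)G]\geq\EE f(V)\cdot\EE G .
\]
For $l=0$, take $f=1$. For $l\geq1$, write $R=R_l$.

Let $l$ be odd. Let $\hat p$ be zero between the smallest and the largest root of $p_l$, and equal to $p_l$ elsewhere. It is continuous and nondecreasing, and $|p_l-\hat p|\leq R^l$ by Lemma~\ref{lem:roots}. So $f=\hat p-R^l$ satisfies $p_l-2R^l\leq f\leq p_l$. By Lemma~\ref{lem:moments},
\[
\EE f(V)>(2R)^l-2R^l\geq0.
\]

Let $l$ be even, and put $f(y)=(y-R)_+^l-R^l$, where $y_+=\max(y,0)$. By Lemma~\ref{lem:roots}, we have $p_l(y)\geq(y-R)^l$ for $y\geq R$, then $p_l(y)\geq-R^l$ for $|y|\leq R$, and $p_l(y)\geq0$ for $y\leq-R$. So $f\leq p_l$. Write $\|\cdot\|_l$ for the $L^l$-norm. Since $l-1$ is odd, Lemma~\ref{lem:moments} gives
\[
\|(V-R)_+\|_l\geq\|V_+\|_{l-1}-R\geq(\EE V^{l-1})^{1/(l-1)}-R>R .
\]
Hence $\EE f(V)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
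By Proposition~\ref{prop:nodes}, \eqref{eq:G} and \eqref{eq:psi},
\begin{equation}\label{eq:final}
\tau_Y^{\fg}(e^{-t})=\prod_b(1-b^4t^4)^{-1}\sum_{l,n\geq0}\EE[p_l(V)G_n]\,\frac{t^{l+n}}{l!}.
\end{equation}
By Proposition~\ref{prop:key}, every term of the sum is nonnegative, and the terms with $n=0$ are positive.
\end{proof}

For $\slt$, the positivity holds already for the logarithm.

\begin{Proposition}\label{prop:log}
For every singularity link $Y$ and every $n\geq1$, the coefficient of $t^n$ in $\log\tau_Y^{\slt}(e^{-t})$ is positive.
\end{Proposition}

\begin{proof}
Here $P_m(X)=2^m|X|^{2m}$, so each $U_m$ has nonnegative coefficients as a polynomial in orthonormal coordinates of the $X_v$. The entries of $C$ are positive by \eqref{eq:field}. By Wick's formula, each joint cumulant of the $U_m$ is a sum of nonnegative terms, indexed by connected pairings. So the logarithm of the expectation in Proposition~\ref{prop:nodes} dominates \eqref{eq:cumulants} coefficient by coefficient. The coefficients of $\log\psi$ and $\log\chi$ have the same absolute values. The estimates in the proof of Lemma~\ref{lem:moments} now give the result.
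\end{proof}

\subsection{The rate of growth}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Write $\tau_Y^{\fg}(e^{-t})=\sum_nc_nt^n$ and $\omega=|\theta|^2d(Y)/2\pi^2$. We first show that $(c_n/n!)^{1/n}\to\omega$.

Keeping only the term with $l=0$ in \eqref{eq:final}, we get $c_n\geq\EE G_n\geq\EE U_n$ for $n\geq2$. The orthogonal projection $\fk\to\ft$ is the average over the maximal torus, and $P_n$ is convex and invariant. Hence $P_n(X)\geq(\theta,X)^{2n}$ for all $X\in\fk$. Using a node with $d_v=d(Y)$ in \eqref{eq:U}, we find
\[
c_n\geq\frac{(2n-1)!!\,\bigl(|\theta|^2d(Y)\bigr)^n}{4n(2\pi)^{2n}} .
\]
This gives $\liminf(c_n/n!)^{1/n}\geq\omega$.

For the upper bound, let $T$ be the maximum of $|\theta|^2|X_v|^2/4\pi^2$ over the nodes. There is an integer $A$ such that $U_m\leq AT^m/m$ for all $m\geq1$. So $\exp\sum_{m\geq1}t^mU_m$ is dominated by $(1-tT)^{-A}$ coefficient by coefficient. Moreover,
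\[
\EE|X_v|^{2n}=(2d_v)^n\prod_{i=0}^{n-1}\Bigl(\frac N2+i\Bigr).
\]
Hence the coefficient of $t^n$ in $\EE\exp\sum_{m\geq1}t^mU_m$ is at most $\omega^nn!$ times a polynomial in $n$. The remaining factor $\psi(t)e^{ct}$ has positive radius of convergence, so $c_n$ satisfies a bound of the same form.

Finally, put $u=1-q$. The series $t=-\log(1-u)$ lies between $u$ and $u/(1-u)$, coefficient by coefficient. Therefore
\[
c_n\leq|\lambda_n^{\fg}(Y)|\leq\sum_{l\leq n}\binom nl c_l .
\]
For any $\omega'>\omega$ we have $c_l\leq A'(\omega')^l\,l!$ with a constant $A'$. The last sum is then at most $A'e^{1/\omega'}(\omega')^nn!$, and the theorem follows.
\end{proof}

\section{Algebraic knots}\label{sec:knots}

Let $J_K(\mu)$ be the quantum $\fg$-invariant of a zero-framed knot $K\subset S^3$ with color $\mu$, normalized to be $1$ for the unknot. Each coefficient of its expansion at $q=1$ is a polynomial in $\mu$. Setting $\mu=0$ in these polynomials defines the series $\langle K\rangle^{\fg}(q)$. For $\slt$, it is the Taylor series at $q=1$ of the Kashaev invariant, viewed as an element of the Habiro ring \cite{Ha08,HuLe07}. Its linear term vanishes, because there is no nonconstant Vassiliev knot invariant of degree one.

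\begin{proof}[Proof of Theorem~\ref{thm:knots}]
Let $\Gamma$ be the graph of the minimal embedded resolution of the curve. It is a negative definite plumbing tree for $S^3$. Take as root the vertex $o$ whose exceptional curve meets the strict transform. Then $K$ is a meridian of the component of $L$ indexed by $o$. We count the strict transform in the degree of $o$, so that $\delta_o=3$. All other vertices have $m_v\leq-2$. Hence all legs have weight at least $2$, and \eqref{eq:U} again defines nonnegative increasing functions $U_m$.

Let $\mu\in\rho+\Lambda$ be strictly dominant. Adding to $L$ a meridian with color $\mu$, and dividing by its quantum dimension, amounts to taking $\mu_{p(o)}=\mu$ in \eqref{eq:QL}. So Steps 1 and 2 of the proof of Proposition~\ref{prop:gauss} show that
\[
J_K(\mu)=q^{f(|\mu|^2-|\rho|^2)/2}\,\Theta(\mathbf k;\mu),
\]
where the integer $f$ corrects the framing. These $\mu$ are Zariski dense, so the identity also holds at $\mu=0$. Applying \eqref{eq:rec2} at the root with $X=0$, and then at all other vertices, we obtain
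\[
\langle K\rangle^{\fg}(e^{-t})=e^{ct}\,\EE\prod_vj_t(X_v)^{2-\delta_v}
\]
for a constant $c$. Average over the leaves as in Proposition~\ref{prop:nodes}. Since the linear term vanishes, the result is
\[
\langle K\rangle^{\fg}(e^{-t})=\sum_{l,n\geq0}\EE[V_0^lG_n]\,\frac{t^{l+n}}{l!},\qquad V_0=U_1-\EE U_1,
\]
with $G_n$ as in \eqref{eq:G}.

The terms with even $l$ are nonnegative. As in \eqref{eq:cumulants}, all cumulants of $V_0$ are nonnegative, and so $\EE V_0^l\geq0$. For odd $l$, the function $V_0^l$ is increasing, and Theorem~\ref{thm:corr} gives $\EE[V_0^lG_n]\geq\EE V_0^l\cdot\EE G_n\geq0$. Thus $c_n\geq\EE G_n\geq\EE U_n>0$ for $n\geq2$.
\end{proof}

The generalized Fishburn numbers of \cite{BB21} are the coefficients of $q^{1-2^m}\langle T(3,2^m)\rangle^{\slt}(q)$ in powers of $1-q$. For $m=1$ they are the Fishburn numbers of \cite{Za01}. Negative powers of $q$ have positive coefficients in $1-q$, so we obtain the following.

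\begin{Corollary}
For every $m\geq1$, all generalized Fishburn numbers of $T(3,2^m)$ are positive.
\end{Corollary}

We end with two possible strengthenings of Theorem~\ref{thm:main}, neither of which follows from our argument.

\begin{Question}
Let $Y$ be a singularity link.
\begin{enumerate}
\item Does Proposition~\ref{prop:log} hold for every $\fg$?
\item Are the coefficients of $\tau_Y^{\fg}$ in powers of $q^{-1}-1$ positive? Equivalently, are all Ohtsuki invariants of $Y$ with the opposite orientation positive?
\end{enumerate}
\end{Question}

\end{document}
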